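\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{condition}[thm]{Condition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\br}{\mathrm{br}}
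\newcommand{\cov}{\mathrm{Cov}}

\title{Quasi-independence for nodal lines\\ beyond integrable correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that crossing events of a smooth centered stationary Gaussian field on $\R^d$ are asymptotically independent as soon as the covariance is $O(|x|^{-\alpha})$ with $\alpha>d-\delta$, where $\delta>0$ depends only on $d$. No positivity, symmetry or spectral assumption is made. Earlier results required integrable correlations. As an application, the box-crossing theorem for nodal lines of Rivera and Vanneuville, proved for $\alpha>4$ and later extended to $\alpha>2$, holds for $\alpha>2-\delta$. We also show that it fails for some $\alpha>0$. The main ingredient is a power saving in the Moore--Shannon bound: in any graph with $n$ edges, the expected number of edges that are pivotal for the connection of two vertices is $O(n^\gamma)$, for an absolute constant $\gamma<1/2$.
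\end{abstract}

\tableofcontents

\section{Introduction}

This article shows that percolation events of a Gaussian field decorrelate faster than the averages of the field do, and applies this fact to nodal lines. Let $f$ be a continuous centered stationary Gaussian field on $\R^d$, $d\geq2$, with \textbf{covariance function} $\kappa(x)=\E[f(0)f(x)]$. For $p\in\R$, its \textbf{level set} and its \textbf{excursion set} are
\[
\calN_p=\{f=-p\}\quad\text{and}\quad\calD_p=\{f\geq-p\}\,.
\]
We begin with the planar application.

\paragraph{Box-crossing estimates for nodal lines.}
A quad is a topological rectangle with piecewise smooth boundary and two distinguished opposite sides. A random set has the box-crossing property if, for each quad $\calQ$, it joins the distinguished sides of $s\calQ$ inside $s\calQ$ with a probability that stays bounded below as $s\to+\infty$.

Using Tassion's method \cite{Tas}, Beffara and Gayet \cite{BG} established this property for $\calD_0$ and $\calN_0$ when $f$ is symmetric, $\kappa\geq0$ and $\kappa(x)=O(|x|^{-\alpha})$ with $\alpha\geq325$. The requirement became $\alpha>16$ in \cite{BM} and $\alpha>4$ in \cite[Theorem 1.1]{RV}. Muirhead and Vanneuville \cite{MV} reached the exponent $2$, with the decay imposed on a convolution square root of $\kappa$. For $\calD_0$, no decay is needed, by the theorem of K\"ohler-Schindler and Tassion \cite{KT}. A nodal line, however, requires a positive crossing and a negative crossing at the same time, and these events are negatively correlated. We go below the exponent $2$ without adding any hypothesis to those of \cite{RV}.

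\begin{thm}\label{t.RSW}
There is an absolute constant $\delta>0$ with the following property. Let $f$ be a planar field satisfying Conditions~\ref{c.basic} and~\ref{c.perco} below, and Condition~\ref{c.decay} for some $\alpha>2-\delta$. For every quad $\calQ$ there are $c>0$ and $s_0<+\infty$ such that, for $s\geq s_0$,
\[
\Pro\left[\calN_0\cap s\calQ\text{ contains a path joining the distinguished sides of }s\calQ\right]\geq c\,.
\]
\end{thm}

In view of \cite{KT}, one might hope that any $\alpha>0$ suffices. This is false.

\begin{prop}\label{p.counter}
There is an isotropic planar field satisfying Conditions~\ref{c.basic} and~\ref{c.perco}, and Condition~\ref{c.decay} for some $\alpha>0$, such that for every quad the probability in Theorem~\ref{t.RSW} has lower limit $0$ as $s\to+\infty$.
\end{prop}

\paragraph{Conditions on the fields.}
The second condition below plays no role in the quasi-independence theorem.

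\begin{condition}\label{c.basic}
The field $f$ is Gaussian, centered, stationary and continuous, $\kappa(0)=1$, and $\kappa$ is $C^8$.
\end{condition}

\begin{condition}[For percolation arguments]\label{c.perco}
We have $d=2$ and $\kappa\geq0$, and $\kappa$ is invariant under the rotation by $\pi/2$ and the reflections in the axes.
\end{condition}

\begin{condition}[Decay with exponent $\alpha>0$]\label{c.decay}
We have $\sup_x|x|^\alpha|\kappa(x)|<+\infty$.
\end{condition}

If $\alpha>d/2$ then $\kappa\in L^2$, so $f$ has a spectral density. In that case its finite-dimensional marginals are automatically non-degenerate.

\paragraph{The quasi-independence result.}
Let each of $\calE_1,\dots,\calE_{k_1+k_2}$ be a box $\prod_j[a_j,b_j]$ or an annulus $x+[-a,a]^d\setminus\,]-b,b[^d$, with non-empty interior. A \textbf{crossing event} of $\calE_i$ asks for a path in $\calE_i\cap\calD_p$, or in $\calE_i\setminus\calD_p$, between two given opposite faces of the box or between the two boundaries of the annulus. When $d=2$, we also count as a crossing event the existence of a circuit, in one of these two sets, that separates the boundaries of the annulus. Put $\calK_1=\bigcup_{i\leq k_1}\calE_i$ and $\calK_2=\bigcup_{i>k_1}\calE_i$.

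\begin{thm}\label{t.qi}
For every $d\geq2$ there is $\delta=\delta(d)>0$ with the following property. Let $f$ satisfy Condition~\ref{c.basic}, and Condition~\ref{c.decay} for some $\alpha>d-\delta$. Let $p\in\R$ and $1\leq D\leq s$. Assume that each $\calE_i$ has diameter at most $s$, and that $\calK_1$ and $\calK_2$ are at distance at least $D$. Let $A$ and $B$ be Boolean combinations of crossing events of $(\calE_i)_{i\leq k_1}$ and of $(\calE_i)_{i>k_1}$ respectively. Then
\[
\big|\Pro[A\cap B]-\Pro[A]\Pro[B]\big|\leq C\,k_1k_2\,s^{d-\delta}D^{-\alpha}\,,
\]
where $C$ depends only on $\kappa$ and $\alpha$.
\end{thm}

For $d=2$ and $D=s$ the bound is $Ck_1k_2\,s^{2-\delta-\alpha}$, whereas \cite{RV} gives $Ck_1k_2\,s^{4-\alpha}$. The estimate of \cite{RV} also covers numbers of components, which we do not treat. It was extended in \cite{BMR} to all topological events in any dimension, with threshold $\alpha>2d$. For monotone events, quasi-independence is known for classes of fields with $\alpha>d$, see \cite{MV,Mui23,Mui24}.

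\begin{remark}
No argument that applies to all increasing events can pass the exponent $d$. For $\kappa(x)=(1+|x|^2)^{-\alpha/2}$ with $\alpha<d$, the signs of the integrals of $f$ over two boxes of size $s$ at distance $s$ remain correlated as $s\to+\infty$. That percolation events should nevertheless decorrelate in a range of exponents below $d$ is predicted by the extended Harris criterion \cite{Wei}; see the introduction of \cite{MRV} and \cite[Section 4]{Mui24}. Theorem~\ref{t.qi} shows that such a range exists in every dimension and at every level.
\end{remark}

\paragraph{Pivotal edges in an arbitrary graph.}
A \textbf{network} is a finite multigraph $G$ with two marked vertices, the terminals, which may coincide. Let $e(G)$ be its number of edges. Open each edge independently with probability $1/2$, and let $I(G)$ be the expected number of edges that are pivotal for the connection of the terminals.

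\begin{thm}\label{t.network}
There are absolute constants $C<+\infty$ and $\gamma\in\,]0,1/2[$ such that $I(G)\leq C\,e(G)^\gamma$ for every network $G$.
\end{thm}

The bound with $\gamma=1/2$ goes back to Moore and Shannon \cite{MS}. It holds for all increasing events, and corresponds to the inequality $\nu\geq2/d$ of \cite{CCFS}; see \cite{DZ} for the link between networks and percolation. On planar lattices a power saving follows from box-crossing estimates \cite{Kes}, and related bounds for short-range Gaussian fields appear in \cite{DM}. What matters here is that $G$ is arbitrary, since it will encode a random environment about which we know almost nothing.

\paragraph{What remains open.}
In the plane, the predicted threshold for quasi-independence is $\alpha=3/2$ \cite{Wei,MRV}. We do not reach it, and our $\delta$ is very small. Theorem~\ref{t.RSW} and Proposition~\ref{p.counter} place the optimal exponent for the box-crossing property of nodal lines strictly between $0$ and $2$.

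\paragraph{Proof sketch.}
For Theorem~\ref{t.network}, we freeze all but a fraction $\lambda$ of the $n$ edges and discard those that no longer matter. We show that at most $\lambda^2n/2$ edges remain on average, for some $\lambda$ bounded away from $0$, and we iterate. This is the method of shrinkage under random restrictions from formula complexity \cite{Sub,Has}. To count the remaining edges we use three known ideas: the comparison of cluster explorations of Aizenman, Kesten and Newman \cite{AKN} (see also \cite{Hut}), a change of parameter as in \cite{New}, and the sampling argument of Karger, Klein and Tarjan \cite{KKT}.

As in \cite{Mui23}, Theorem~\ref{t.qi} reduces to showing that the level at which a crossing appears is not too concentrated. We condition on most of the field and extract from the remainder independent multiples of bumps with disjoint supports. The bumps may oscillate, but they are positive at all the nearly critical points, so they act monotonically on crossings. A small change in the coefficient of a typical bump affects at most one saddle, which behaves like an edge of a network. Theorem~\ref{t.network} controls these bumps. The others are so rare that a square-root bound is enough.

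\paragraph{Outline.}
Theorems~\ref{t.network}, \ref{t.qi} and~\ref{t.RSW} are proved in Sections~\ref{s.network}, \ref{s.qi} and~\ref{s.RSW}, and Proposition~\ref{p.counter} in Section~\ref{s.counter}. Appendix~\ref{s.tools} collects the classical tools.

\section{Pivotal edges in networks: the proof of Theorem~\ref{t.network}}\label{s.network}

In this section $C$ denotes absolute constants, and $C_a$ constants that depend only on a parameter $a$.

\subsection{Random minors}

To \textbf{prune} a network is to remove the edges that lie on no self-avoiding path between the terminals, and then the isolated vertices other than the terminals. The edges that remain are exactly those on which the connection event depends. The \textbf{branch vertices} of a pruned network $H$ are the terminals and the vertices of degree at least $3$. We write $\br(H)$ for their number.

\begin{defi}
Let $\lambda\in\,]0,1[$. Independently for each edge of $G$, keep it with probability $\lambda$, contract it with probability $(1-\lambda)/2$, and delete it otherwise. Then prune. The result is denoted by $G_\lambda$.
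\end{defi}

Declare contracted edges open and deleted edges closed, and toss fair coins for the kept ones. This gives a percolation of parameter $1/2$ that is independent of the set of kept edges. Hence
\begin{equation}\label{e.restriction}
\E[I(G_\lambda)]=\lambda I(G)\,.
\end{equation}
Moreover, pruning does not change the connection event, so $e((G_\lambda)_{1/3})$ has the law of $e(G_{\lambda/3})$.

We write $\Pro_q$ for percolation of parameter $q$ on $G$, and $K_x$ for the open cluster of a vertex $x$, seen as a subgraph. The size $|K|$ of a cluster is the number of edges of $G$, open or closed, with an endpoint in $K$. Theorem~\ref{t.network} follows from two lemmas.

\begin{lemma}\label{l.threads}
If $H$ is pruned, then $\E[e(H_{1/3})]\leq e(H)/18+C\,\br(H)$.
\end{lemma}

\begin{lemma}\label{l.branch}
Let $n=e(G)\geq1$, $\lambda\in\,]0,1/3]$ and $a\in\,]0,1[$, and set
\[
\theta(\lambda)=\frac1{2n}\sum_x\deg(x)\,\Pro_{1/2}\left[a\lambda^{-2}<|K_x|\leq a^{-1}\lambda^{-2}\right]\,.
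\]
Then $\E[\br(G_\lambda)]\leq2+\lambda^2n\big(C\sqrt a+C_a\sqrt{\theta(\lambda)}\big)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t.network}]
Let $n=e(G)\geq1$. For $j\geq1$ put
\[
x_j=9^j\,\E[e(G_{3^{-j}})]/n\,,\qquad y_j=9^j\,\E[\br(G_{3^{-j}})]/n\,.
\]
We have $x_1\leq3$, and Lemma~\ref{l.threads} gives $x_{j+1}\leq x_j/2+Cy_j$. A given size belongs to at most $C_a$ of the intervals $]a9^j,a^{-1}9^j]$, so $\sum_j\theta(3^{-j})\leq C_a$. By Lemma~\ref{l.branch} and the Cauchy--Schwarz inequality, for every integer $L\geq1$,
\[
\sum_{j=1}^Lx_j\leq6+C\sum_{j=1}^Ly_j\leq6+C\sqrt a\,L+C_a\sqrt L+C\,9^L/n\,.
\]
Choose absolute constants $a$, then $L$, then $n_0$, so that the right-hand side is at most $L/2$ for $n\geq n_0$. Every network with $n\geq n_0$ edges then admits some $j\leq L$ with
\begin{equation}\label{e.shrink}
\E[e(G_{3^{-j}})]\leq9^{-j}n/2\,.
\end{equation}

Fix $\gamma\in\,]0,1/2[$ such that $3^{L(1-2\gamma)}2^{-\gamma}<1$. Given $m\geq1$, let $M>0$ be the maximum of $I(G)/e(G)^\gamma$ over networks with $1\leq e(G)\leq m$. If $n_0\leq n\leq m$, then \eqref{e.restriction}, Jensen's inequality and \eqref{e.shrink} give
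\[
I(G)\leq3^jM\,(9^{-j}n/2)^\gamma<Mn^\gamma\,.
\]
So the maximum is attained at a network with fewer than $n_0$ edges. Thus $M\leq n_0$, whatever $m$ is.
\end{proof}

\subsection{Counting edges and branch vertices}

\begin{proof}[Proof of Lemma~\ref{l.threads}]
The edges of $H$ are partitioned into \emph{threads}, that is, paths between branch vertices with no branch vertex in their interior. No edge of a thread survives in $H_{1/3}$ if one of its edges is deleted, or if its two ends are joined by contracted edges. Threads with at least $9$ edges therefore contribute at most $(2/3)^9e(H)\leq e(H)/18$ to the expectation.

Examine the other threads one after the other. Call a thread \emph{fresh} if its ends are not joined by earlier threads all of whose edges were contracted. Only fresh threads can contribute. Given the past, a fresh thread is entirely contracted with probability at least $3^{-8}$. The threads that are both fresh and entirely contracted form a forest on the branch vertices, so there are at most $\br(H)$ of them. The expected number of fresh threads is thus at most $3^8\br(H)$, and each has at most $8$ edges.
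\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.branch}]
The cluster $K_x$ can be discovered by revealing, one at a time, the $|K_x|$ edges that touch it. Stop this exploration after at most $V$ steps. If $q,q'\in[1/3,2/3]$ and $|q-q'|\leq\lambda$, the likelihood ratio of the stopped exploration has second moment at most $(1+\frac92\lambda^2)^V$. So, for every function $\Psi\geq0$,
\begin{equation}\label{e.change}
\E_q\big[\Psi(K_x)\un_{|K_x|\leq V}\big]\leq e^{3\lambda^2V}\,\E_{q'}\big[\Psi(K_x)^2\un_{|K_x|\leq V}\big]^{1/2}\,.
\end{equation}
Let $q_\pm=(1\pm\lambda)/2$. The vertices of $G_\lambda$ are clusters of contracted edges, and these edges form a percolation of parameter $q_-$. We count the branch vertices that contain no terminal according to their size, using that $|K|\leq\sum_{x\in K}\deg(x)$.

\smallskip
\emph{Large clusters.} At most $2a\lambda^2n$ clusters have size greater than $a^{-1}\lambda^{-2}$.

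\smallskip
\emph{Intermediate clusters.} By \eqref{e.change} with $q'=1/2$ and Jensen's inequality, the expected number of clusters with size in $]a\lambda^{-2},a^{-1}\lambda^{-2}]$ is at most $a^{-1}\lambda^2e^{3/a}\cdot2n\sqrt{\theta(\lambda)}$.

\smallskip
\emph{Small clusters.} Let $K$ be a connected subgraph containing no terminal. Take a percolation of parameter $q_+$ on the edges that do not touch $K$. Let $m(K)$ be the number of edges of $G$ from $K$ to a vertex that is joined to a terminal in this percolation. Put $\Psi(K)=\E[m(K)^3]$, and $\Psi(K)=0$ if $K$ contains a terminal.

Condition on $K$ being a cluster of contracted edges. The edges that leave $K$ are then kept independently, each with probability at most $2\lambda$. Away from $K$, the non-deleted edges form an independent percolation of parameter $q_+$. An edge of $G_\lambda$ at $K$ lies on a self-avoiding path between the terminals, so it leads to a terminal without returning to $K$. It is therefore a kept edge counted by $m(K)$. Consequently, $K$ is a branch vertex with conditional probability at most $8\lambda^3\Psi(K)$.

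We now work under $\Pro_{q_+}$. Let $U$ be the union of the clusters of the terminals. For $x\notin U$, let $m_x$ be the number of edges between $K_x$ and $U$. Given $K_x=K$, it has the law of $m(K)$. Consider the sum $\Sigma$ of $\un_{e\text{ open}}-q_+$ over the edges $e$ that touch $K_x$, and the same sum $\Sigma'$ over the edges that touch $K_x$ but not $U$. Then
\[
q_+m_x=\Sigma'-\Sigma\,.
\]
The sum $\Sigma$ is the final value of a martingale with increments bounded by $1$, obtained by exploring $K_x$. The same is true of $\Sigma'$: first reveal the edges that touch $U$, then explore $K_x$ in the rest of the graph. If $|K_x|\leq V$, both martingales take at most $V$ steps. Azuma's inequality gives
\[
\E_{q_+}\big[\Psi(K_x)^2\un_{|K_x|\leq V}\big]\leq\E_{q_+}\big[m_x^6\,\un_{x\notin U,\ |K_x|\leq V}\big]\leq CV^3\,.
\]
Let $V\leq2a\lambda^{-2}$. By \eqref{e.change}, the expected number of branch vertices that contain no terminal and have size in $]V/2,V]$ is at most
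\[
8\lambda^3\cdot\frac2V\sum_x\deg(x)\,\E_{q_-}\big[\Psi(K_x)\un_{|K_x|\leq V}\big]\leq C\lambda^3n\sqrt V\,.
\]
The sum over dyadic $V\leq2a\lambda^{-2}$ is at most $C\sqrt a\,\lambda^2n$.
\end{proof}

\subsection{A consequence for Gaussian vectors}

A function of $\omega\in\{-1,1\}^J$ is a \textbf{network function} if it is the indicator that the terminals are connected in a network with edge set $J$, where the state of the edge $i$ is a function of $\omega_i$ alone. By Theorem~\ref{t.network}, for uniform $\omega$ it has at most $C|J|^\gamma$ pivotal coordinates on average. We extend $\omega$ by $0$ outside $J$. Adding a number to a vector means adding it to each coordinate.

\begin{prop}\label{p.vector}
Let $r\geq1$, $\tau\in\,]0,1/(2r)]$ and $b_1,\dots,b_n\in[0,r]$. Let $\Phi:\R^n\to\{0,1\}$ be Borel and non-decreasing. Assume that $\omega\mapsto\Phi(x+\tau\omega)$ is a network function on $\{-1,1\}^J$ whenever $x\in\R^n$ and $J\subseteq\{i:|x_i|<b_i\}$. Then, for a standard Gaussian vector $\xi$ and $\mu\in[0,1]$,
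\[
\E[\Phi(\xi+\mu)-\Phi(\xi-\mu)]\leq C\mu\Big(\tau^{-1}n^\gamma+\Big(\sum_ie^{-b_i^2/4}\Big)^{1/2}\Big)\,.
\]
\end{prop}

\begin{proof}
Let $\varrho$ be the standard Gaussian density, and fix $u\in[-1,1]$. Given $(\xi_j)_{j\neq i}$, the map $\xi_i\mapsto\Phi(\xi+u)$ jumps from $0$ to $1$ at some $t_i\in[-\infty,+\infty]$. For a bounded Lipschitz function $\nu$, integration in $\xi_i$ gives
\begin{equation}\label{e.ipp}
\E\big[\Phi(\xi+u)\,(\xi_i\nu(\xi_i)-\nu'(\xi_i))\big]=\E[\nu(t_i)\varrho(t_i)]\,.
\end{equation}
The case $\nu=1$ shows that $\frac{d}{du}\E[\Phi(\xi+u)]=\sum_i\E[\varrho(t_i)]$. We split this sum into two parts.

First take $\nu_i(y)=\min(1,(|y|-b_i+3)_+)$. The variables $\xi_i\nu_i(\xi_i)-\nu_i'(\xi_i)$ are independent and centered, with variances at most $Ce^{-b_i^2/4}$. By \eqref{e.ipp} and the Cauchy--Schwarz inequality,
\[
\sum_i\E\big[\varrho(t_i)\un_{|t_i|\geq b_i-2}\big]\leq C\Big(\sum_ie^{-b_i^2/4}\Big)^{1/2}\,.
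\]

Next, $\varrho(y)/\varrho(y')\in[1/2,2]$ when $|y|\leq r$ and $|y-y'|\leq\tau$. So the measure $\frac12\varrho(y)\un_{|y|<b_i-1}\,dy$, convolved with the uniform law on $\{-\tau,\tau\}$, is dominated by the Gaussian law. We can thus sample the $\xi_i$ independently as follows. According to this sub-probability measure, the index $i$ is \emph{active} with a center $y_i$, and then $\xi_i=y_i+\tau\omega_i$ for a fair sign $\omega_i$. Otherwise $\xi_i$ is drawn from the remaining mass.

Given everything but the signs, $\Phi(\xi+u)$ is a network function. The sign $\omega_i$ is pivotal as soon as $i$ is active and $|y_i-t_i|<\tau$. Given $t_i$, this has probability at least $\tau\varrho(t_i)/2$ if $|t_i|<b_i-2$. Hence
\[
\sum_i\E\big[\varrho(t_i)\un_{|t_i|<b_i-2}\big]\leq C\tau^{-1}n^\gamma\,.
\]
We conclude by integrating over $u\in[-\mu,\mu]$.
\end{proof}

\section{Quasi-independence for Gaussian fields: the proof of Theorem~\ref{t.qi}}\label{s.qi}

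\subsection{Reduction to an estimate on thresholds}

Let $\calE$ be a box with two chosen opposite faces, or an annulus with its two boundaries. We call these two sets the \emph{targets}. The \textbf{threshold} of a bounded function $\varphi$ is
\[
T(\varphi)=\sup_\Gamma\,\inf_\Gamma\varphi\,,
\]
where $\Gamma$ ranges over the paths in $\calE$ between the targets. The map $T$ is $1$-Lipschitz for the supremum norm, and $T(\varphi+c)=T(\varphi)+c$ for constants $c$. For continuous $\varphi$, we have $T(\varphi)>0$ exactly when $\{\varphi>0\}$ contains such a path.

For $t\in[0,1[$, let $f_t=tf+\sqrt{1-t^2}f'$, where $f'$ is an independent copy of $f$.

\begin{prop}\label{p.threshold}
There is $\delta_0=\delta_0(d)\in\,]0,1[$, and for each $N\geq1$ there is $\beta=\beta(d,N)\in\,]0,1/2]$, with the following property. Let $f$ satisfy Condition~\ref{c.basic}, and Condition~\ref{c.decay} with exponent $d-\beta$. Let $s\geq1$, $w=s^{-N}$, $u\in\R$ and $t\in[0,1[$. If $\calE$ has diameter at most $s$, then
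\[
\Pro\big[|T(f)-u|\leq w,\ |T(f_t)-u|\leq w\big]\leq C(\kappa,N)\,\frac{w^2s^{d-\delta_0}}{1-t}\,.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.qi}]
Take $\delta=\min(\delta_0/2,\beta(d,d))$ and $N=\max(\alpha,d)$. Proposition~\ref{p.threshold} then applies, whether $\alpha\leq d$ or $\alpha>d$.

Let $\mathbf T(f)$ be the vector of the numbers $T(f)+p$ and $T(-f)-p$, over all $\calE_i$ with $i\leq k_1$ and all choices of targets. It has at most $2dk_1$ coordinates. When none of them vanishes, their signs determine whether $A$ occurs; for circuits this is planar duality. Let $O$ be the union of the open orthants that correspond to $A$, and put
\[
U(f)=\min\big(1,\,w^{-1}\mathrm{dist}_\infty(\mathbf T(f),O^c)\big)\,.
\]
Let $W_A$ be the closed set of functions for which some coordinate of $\mathbf T$ lies in $[-w,w]$. The map $U$ is $w^{-1}$-Lipschitz for the supremum norm on $\calK_1$. Outside $W_A$ it is locally constant, and $U(f)=\un_A$. Define $V$ and $W_B$ from $B$ in the same way.

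Apply \eqref{e.covformula} to the values of the step function $x\mapsto f(\lfloor nx\rfloor/n)$. The gradients of $U$ and $V$ have $\ell^1$ norm at most $w^{-1}$, and they vanish outside $W_A$ and $W_B$. Letting $n\to+\infty$, we get
\[
|\cov(U(f),V(f))|\leq CD^{-\alpha}w^{-2}\int_0^1\Pro[f\in W_A,\ f_t\in W_B]\,dt\,.
\]
The fields $f$ and $f_t$ can be realized as the sums of a common copy of $\sqrt t\,f$ and of two independent copies of $\sqrt{1-t}\,f$. A union bound over pairs of coordinates, the Cauchy--Schwarz inequality and Proposition~\ref{p.threshold} therefore bound the integrand by
\[
Ck_1k_2\min\big(1,\,w^2s^{d-\delta_0}/(1-t)\big)\,.
\]
The case $t=0$ of the proposition also gives $\Pro[f\in W_A\cup W_B]\leq C(k_1+k_2)ws^{d/2}$. Altogether,
\[
\big|\Pro[A\cap B]-\Pro[A]\Pro[B]\big|\leq Ck_1k_2\big(D^{-\alpha}s^{d-\delta_0}\log(2s)+s^{d/2-N}\big)\,.
\]
Since $s^{-N}\leq D^{-\alpha}$, the theorem follows.
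\end{proof}

The rest of the section proves Proposition~\ref{p.threshold}. We may assume that $s$ is large and that $\calE\subseteq B(0,s)$.

\begin{notation}\label{n.parameters}
With $\gamma$ as in Theorem~\ref{t.network}, set
\[
\tau=s^{-(1-2\gamma)/2}\,,\qquad\ell=\tau^{1/(32(d+1))}\,,\qquad\sigma=\ell^{1/16}=:s^{-\delta_0}\,.
\]
Fix an integer $k=k(d,N)\geq2$ such that $\sigma^k\leq s^{-2N-d}$. Let $r=s^\eps$ and $\beta=\eps/(10(N+3))$, where $\eps=\eps(d,N)\in\,]0,1[$ is chosen last.

Constants $C,c$ may depend on $\kappa$, $N$ and $\eps$. We write $X\lesssim Y$ if $X\leq Cr^{C'}Y$ for an exponent $C'$ that \textbf{depends only on $d$ and $N$}. Finitely many such exponents occur, and we take $\eps$ so small that $r^{C'}\leq\sigma^{-1}$ for all of them. Finally, $\|\cdot\|$ denotes the $C^3$ norm on $B(0,2s)$.
\end{notation}

\subsection{A nearby field with localized perturbations}

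The field $f$ may be analytic. We first replace it by a very close field whose Cameron--Martin space contains compactly supported functions of moderate norm.

\begin{lemma}\label{l.proxy}
There is a centered stationary Gaussian field $F$, jointly Gaussian with $f$, with the following properties.
\begin{enumerate}
\item Outside an event whose probability is smaller than any power of $s$, we have $\sup_\calE|F-f|\leq w$ and $\|F\|\leq r$.
\item There are $\zeta_0\in\R^d$ with $|\zeta_0|\leq C$, and an integer $M$ that does not depend on $s$, such that the Cameron--Martin norm of $F$ satisfies
\begin{equation}\label{e.CM}
\big\|\mathrm{Re}\big(e^{i\zeta_0\cdot x}a(x/R)\big)\big\|_\calH\leq CR^{d/2}\|a\|_{H^M(\R^d)}
\end{equation}
for all $R\geq r$ and all smooth compactly supported complex functions $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S=s^{N+3}$. Let $\Theta$ be a smooth, even, compactly supported, positive definite function with $\Theta(0)=1$. Let $\Xi$ be the stationary Gaussian field on $\R^d\times\R^d$ with covariance $\kappa(x)\Theta(y)$, and realize $f$ as $\Xi(\cdot,0)$. Let $f_*$ be an independent field with spectral density $(1+|\zeta|)^{-d-9}$. Put
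\[
F(x)=\Xi(x,x/S)+S^{-1}f_*(x)\,.
\]
By \eqref{e.sup}, outside an event of the required probability we have $\|F\|\leq r$, $\|f_*\|\leq s$, and $|\nabla\Xi|\leq s$ on $B(0,s)\times B(0,1)$. Then $|F-f|\leq2s^2/S\leq w$ on $\calE$, which proves the first item.

Let $\rho_S\geq0$ be the spectral density of $\kappa\,\Theta(\cdot/S)$. As $s\to+\infty$, it converges in $L^2$ to the spectral density of $f$. So, for some $c>0$ and all large $s$, the set $\{\rho_S\geq2c\}\cap B(0,1/c)$ has volume at least $c$. In a tiling of $\R^d$ by cubes of side $r^{-1/2}$, this set meets at least $cr^{d/2}$ cubes.

Let $q=d/(1-\beta)\in\,]d,2d]$, with conjugate exponent $q'$. The Hausdorff--Young inequality and Condition~\ref{c.decay} give
\[
\|\nabla\rho_S\|_{L^q}\leq C\big\||x|\,\kappa(x)\Theta(x/S)\big\|_{L^{q'}}\leq CS^{1-d+\beta+d/q'}=CS^{2\beta}\,.
\]
By Morrey's inequality, the oscillation of $\rho_S$ on a cube $Q$ of the tiling is at most $C\|\nabla\rho_S\|_{L^q(Q)}$. It exceeds $c$ on at most $CS^{2\beta q}\leq Cr^{2d/5}$ cubes. Hence $\rho_S\geq c$ on some cube $Q$, whose center $\zeta_0$ is bounded.

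The spectral density of $F$ is the even function $\rho_F=\rho_S+S^{-2}(1+|\zeta|)^{-d-9}$. Outside $Q$ we have $R|\zeta-\zeta_0|\geq\sqrt r/2$. So, for $M$ large in terms of $d$, $N$ and $\eps$,
\[
1/\rho_F(\zeta)\leq C(1+R|\zeta-\zeta_0|)^{2M}\qquad\text{for all }\zeta\in\R^d\,.
\]
Since $\|h\|_\calH^2$ is a constant multiple of $\int|\hat h|^2/\rho_F$, this gives \eqref{e.CM}.
\end{proof}

\subsection{Nearly critical points are sparse and simple}

\begin{defi}\label{d.critical}
The \textbf{walls} are the hyperplanes, at most $4d$ in number, that contain a facet of $\calE$. Let $\nabla^*\varphi(x)$ be the gradient of $\varphi$ with the components normal to the walls through $x$ set to zero. For $\lambda\geq0$, a point $x\in\calE$ is \textbf{$\lambda$-critical} for $\varphi$ if
\[
|\varphi(x)|\leq\lambda\quad\text{and}\quad|\nabla^*\varphi(x)|\leq\sqrt\lambda\,.
\]
For $j\in\{1,2\}$, we say that $\varphi$ is \textbf{$j$-irregular} in a set if this set contains, off the walls, one of the following:
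\begin{itemize}
\item two $j^2\tau$-critical points at distance at least $\ell$;
\item a $j^2\tau$-critical point where the Hessian has an eigenvalue of modulus at most $j\sqrt\ell$.
\end{itemize}
\end{defi}

\begin{lemma}\label{l.sparse}
Let $\varphi=c_0F-u$ with $c_0\in[1/2,1]$, and let $\mathfrak B$ be a ball of radius $r^2$.
\begin{enumerate}
\item The probability that $\mathfrak B$ contains $k$ points that are $\sigma$-critical for $\varphi$, with mutual distances at least $r^{-k-2}$, is $\lesssim\sigma^k$.
\item The probability that $\varphi$ is $2$-irregular in $\mathfrak B$ is $\lesssim\tau\sqrt\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Density bound.} Let $x_1,\dots,x_m$, with $m\leq k$, lie in a ball $B(z,R)$ of radius $R=2r^2$ and have mutual distances at least $\Delta\in\,]0,1]$. Let $\mathbf J(h)$ be the vector of the partial derivatives of order at most $2$ of a function $h$ at these points. We claim that each unit vector $\mathbf v$ equals $\mathbf J(h)$ for some $h$ with $\|h\|_\calH\lesssim\Delta^{-4m}$.

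Take $h(x)=\mathrm{Re}\big(e^{i\zeta_0\cdot x}(\chi P)((x-z)/R)\big)$, where $\chi$ is a fixed cutoff equal to $1$ near the unit ball and $P$ is a complex polynomial. It suffices to give $P$ prescribed $2$-jets, of size $\lesssim1$, at the points $y_j=(x_j-z)/R$. This is achieved by $P=\sum_jP_j\Pi_j$, where $\Pi_j(y)=\prod_{l\neq j}|y-y_l|^4$ and $P_j$ is the Taylor polynomial of order $2$, at $y_j$, of the prescribed jet divided by $\Pi_j$. The degree of $P$ is at most $4m$ and its coefficients are $\lesssim\Delta^{-4m}$. The claim follows from \eqref{e.CM}.

Now $1=\mathbf v\cdot\mathbf J(h)\leq\|h\|_\calH\,\mathrm{Var}(\mathbf v\cdot\mathbf J(F))^{1/2}$, which bounds from below the least eigenvalue of the covariance of $\mathbf J(F)$. So any $j$ coordinates of $\mathbf J(\varphi)$ have a joint density $\lesssim\Delta^{-4mj}$.

\smallskip
\emph{Union bound.} By Lemma~\ref{l.proxy} we may assume $\|F\|\leq r$. Let $x$ be $\lambda$-critical, let $\Lambda$ be the intersection of the walls through $x$ (or $\R^d$ if there is none), and let $d'=\dim\Lambda$. Move $x$ to the nearest point of a fixed grid of $\Lambda$ with mesh $\sqrt\lambda/r$. There, $|\varphi|\leq C\lambda$, the gradient along $\Lambda$ is at most $C\sqrt\lambda$, and the Hessian has changed by at most $C\sqrt\lambda$. The number of grid points near $\mathfrak B$ is $\lesssim\lambda^{-d'/2}$, and the two constraints define a set of volume $C\lambda^{1+d'/2}$. Apart from the density, each $\lambda$-critical point therefore costs a factor $\lesssim\lambda$.

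For the first item, take $\lambda=\sigma$. The mesh is much smaller than $r^{-k-2}$, by the choice of $\eps$. We may take $\Delta=r^{-k-2}/2$, so the density is $\lesssim1$.

For the second item, take $\lambda=4\tau$. Two points at distance at least $\ell$ have probability $\lesssim\tau^2\ell^{-16(d+1)}=\tau^{3/2}$. The symmetric matrices with norm at most $r$ and an eigenvalue of modulus at most $3\sqrt\ell$ form a set of volume $\lesssim\sqrt\ell$. So the other alternative has probability $\lesssim\tau\sqrt\ell$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{p.threshold} via networks}

Let $v=\min(\sqrt{1-t},\,\sigma/r^2)$, and write $F=\sqrt{1-v^2}F'+vF''$ with $F',F''$ independent copies of $F$. Put
\[
\varphi=F-u\,,\qquad\varphi'=\sqrt{1-v^2}F'-u\,,\qquad Y=\Pro\big[|T(\varphi)|\leq2w\,\big|\,F'\big]\,.
\]
The quantity $\E[Y^2]$ is the probability that two copies of $F$ with correlation $1-v^2$ both have their threshold within $2w$ of $u$. By Jensen's inequality it increases with the correlation, and $1-v^2\geq t$. By Lemma~\ref{l.proxy} and the choice of $\eps$, it therefore suffices to prove
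\begin{equation}\label{e.goal}
\E[Y^2]\lesssim\frac{w^2s^d\sigma^2}{1-t}\,.
\end{equation}

\medskip
\emph{Step 1: independent bumps.} Let $Z$ be the compact set of $\sigma$-critical points of $\varphi'$. Let $\calG'$ be the event that $\|F'\|\leq r$ and that no ball of radius $r^2/2$ contains $k$ points of $Z$ with mutual distances at least $r^{-k-2}$. By Lemma~\ref{l.sparse}, it fails with probability $\lesssim s^d\sigma^k\leq w^2$. Condition on $F'$ and assume that $\calG'$ holds.

Choose a maximal $r^{-k-2}$-separated subset $X$ of $Z$, greedily in lexicographic order. Join two points of $X$ when they are at distance at most $3r$, and let $X_1,\dots,X_n$ be the connected components. Then $n\leq Cs^d$. Since $3kr<r^2/2$, each $X_i$ has fewer than $k$ points. The open $r$-neighborhoods $\Omega_i$ of the $X_i$ are disjoint.

Fix a smooth $\chi$, compactly supported in the open unit ball and equal to $1$ on $B(0,1/2)$. Let $P_i$ be the polynomial of degree less than $|X_i|$ that interpolates $y\mapsto e^{-iy}$ at the real nodes $\zeta_0\cdot z$, $z\in X_i$, counted with multiplicity. The divided differences of $e^{-iy}$, which are the coefficients in Newton's formula for $P_i$, have modulus at most $1$. Define
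\[
h_i(x)=\mathrm{Re}\big(e^{i\zeta_0\cdot x}P_i(\zeta_0\cdot x)\big)\Big(1-\prod_{z\in X_i}\big(1-\chi((x-z)/r)\big)\Big)\,.
\]
This function is compactly supported in $\Omega_i$ and equals $1$ on $X_i$. It has the form $\mathrm{Re}(e^{i\zeta_0\cdot x}a_i(x/r))$, where $a_i$ and its derivatives up to order $\max(M,3)$ are bounded by $Cr^k$. Hence $\|h_i\|\leq Cr^k$, and $h_i\geq1/2$ in a neighborhood of $Z\cap\Omega_i$.

The supports of the $a_i$ are disjoint and have bounded volume. So \eqref{e.CM} gives, for large $s$ and all real $c_i$,
\[
\Big\|\sum_ic_i\,r^{-k-d}h_i\Big\|_\calH^2\leq\sum_ic_i^2\,.
\]
By \eqref{e.split}, we can write $F''=F'''+\sum_i\xi_i\,r^{-k-d}h_i$, where $\xi$ is a standard Gaussian vector independent of $F'''$. Thus
\[
\varphi=g+\sum_i\xi_i\psi_i\,,\qquad g=\varphi'+vF'''\,,\qquad\psi_i=vr^{-k-d}h_i\,,\qquad\|\psi_i\|\leq v\,.
\]
Let $\calG=\calG'\cap\{\|F'''\|\leq2r\}$, an event determined by $(F',g)$. With probability at least $1-Cw^2$, we have $\|F''\|\leq r$ and $\max_i|\xi_i|\leq r-1$. Consequently,
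\begin{equation}\label{e.good}
1-\Pro\big[\calG,\ \max_i|\xi_i|\leq r-1\big]\lesssim w^2\,.
\end{equation}
In Steps 2 and 3 we fix $(F',g)$ such that $\calG$ holds.

\medskip
\emph{Step 2: monotonicity.} For $x\in\R^n$, let $\bar x_i$ be the projection of $x_i$ on $[-r,r]$, and put
\[
\varphi_x=g+\sum_i\bar x_i\psi_i\,,\qquad\Phi(x)=\un_{T(\varphi_x)>0}\,.
\]
We have $\|\varphi_x-\varphi'\|\leq3rv\leq3\sigma/r$. So every $\tau$-critical point of $\varphi_x+y$, for a constant $|y|\leq3w$, belongs to $Z$. In a neighborhood of $Z$, all the $\psi_i$ are non-negative and their sum is at least $vr^{-k-d}/2$. By Lemma~\ref{l.deform}, the function $\Phi$ is non-decreasing.

Let $\mu=6wr^{k+d}/v$. Suppose that $\mu\leq1$, that $\max_i|\xi_i|\leq r-1$, and that $|T(\varphi)|\leq2w$. Near $Z$ we have $\varphi_{\xi+\mu}\geq\varphi+3w$ and $\varphi_{\xi-\mu}\leq\varphi-3w$. Since $T(\varphi+3w)>0>T(\varphi-3w)$, Lemma~\ref{l.deform} gives
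\begin{equation}\label{e.window}
\Phi(\xi+\mu)-\Phi(\xi-\mu)=1\,.
\end{equation}

\medskip
\emph{Step 3: the network.} If $\Omega_i$ meets a wall, put $b_i=0$. Otherwise put
\[
b_i=\min\big(r-1,\ \inf\{|y|:g+y\psi_i\text{ is $1$-irregular in }\Omega_i\}\big)\,.
\]
We check the hypothesis of Proposition~\ref{p.vector}. Fix $x\in\R^n$ and $J\subseteq\{i:|x_i|<b_i\}$, and let $i\in J$.

If $\varphi_x$ has no $\tau$-critical point in $\Omega_i$, set $\chi_i=0$. Otherwise pick one, $z_i$. All the others lie in $B(z_i,\ell)$. Since $z_i\in Z$, the closed ball $B_i$ of center $z_i$ and radius $3\ell$ lies in $\Omega_i$. Let $\chi_i$ be a smooth cutoff that equals $1$ on $B(z_i,2\ell)$, is supported in the interior of $B_i$, and has gradient at most $2/\ell$. Consider the two functions
\[
\varphi_{x+\tau\omega}=\varphi_x+\tau\sum_{i\in J}\omega_i\psi_i\qquad\text{and}\qquad\widetilde\varphi_\omega=\varphi_x+\tau\sum_{i\in J}\omega_i\chi_i\psi_i\,.
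\]
A convex combination of them differs from $\varphi_x$ by at most $\tau$, and its gradient differs by at most $3\tau/\ell\leq\sqrt\tau$. Its $0$-critical points are therefore $\tau$-critical for $\varphi_x$, and the two functions coincide near such points. Lemma~\ref{l.deform}, used in both directions, shows that
\[
\Phi(x+\tau\omega)=\un_{T(\widetilde\varphi_\omega)>0}\,.
\]

We claim that $\{\varphi_x>0\}\cap\partial B_i$ has at most two components. Let $H$ be the Hessian of $\varphi_x$ at $z_i$, and let $Q(\theta)=\theta\cdot H\theta$ on the unit sphere. By Taylor's formula, the $C^1$ distance between $Q$ and $\theta\mapsto\frac2{9\ell^2}\varphi_x(z_i+3\ell\theta)$ is at most
\[
C\big(\tau\ell^{-2}+\sqrt\tau\,\ell^{-1}+r\ell\big)=o(\sqrt\ell)\,.
\]
On the other hand, $|Q|+|\nabla Q|\geq|H\theta|\geq\sqrt\ell$, where the gradient is taken on the sphere. So $0$ is a regular value of all convex combinations of these two functions, and their positive sets are isotopic. The set $\{Q>0\}$ deformation retracts onto the unit sphere of the positive eigenspace of $H$. This proves the claim.

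Outside the interiors of the $B_i$, the set $\calE\cap\{\widetilde\varphi_\omega>0\}$ does not depend on $\omega$. Take its path components as vertices, and merge those that meet a given target into a terminal. If $\{\varphi_x>0\}\cap\partial B_i$ has two components, let the edge $i$ join the vertices that contain them. Declare it open when these two components are connected in $B_i\cap\{\widetilde\varphi_\omega>0\}$; this depends only on $\omega_i$. The other indices of $J$ are loops, and we discard the isolated vertices other than the terminals. A crossing can be taken polygonal, so $T(\widetilde\varphi_\omega)>0$ exactly when the terminals are connected. Thus $\omega\mapsto\Phi(x+\tau\omega)$ is a network function.

Proposition~\ref{p.vector} and \eqref{e.window} now give, on $\calG$,
\begin{equation}\label{e.conditional}
\Pro\big[|T(\varphi)|\leq2w,\ \max_i|\xi_i|\leq r-1\,\big|\,F',g\big]^2\leq C\mu^2\Big(\tau^{-2}s^{2d\gamma}+\sum_ie^{-b_i^2/4}\Big)\,.
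\end{equation}
This holds trivially if $\mu>1$.

\medskip
\emph{Step 4: the exceptional bumps.} The number of sets $\Omega_i$ that meet a wall is $\lesssim s^{d-1}$. The indices with $b_i=r-1$ contribute at most $1$ to $\sum_ie^{-b_i^2/2}$.

For any other index, there is $y$ with $|y|\leq b_i+\tau$ such that $g+y\psi_i$ is $1$-irregular in $\Omega_i$. Given $(F',g)$, we have $|\xi_i-y|\leq\tau$ with probability at least $c\tau e^{-b_i^2/2}$, and then $\varphi$ is $2$-irregular in $\Omega_i$. The sets $\Omega_i$ are contained in balls of radius $r^2$ centered at distinct points of $\Z^d\cap B(0,2s)$. By the second item of Lemma~\ref{l.sparse},
\[
\E\Big[\un_\calG\sum_ie^{-b_i^2/2}\Big]\lesssim s^{d-1}+\tau^{-1}s^d\,\tau\sqrt\ell\lesssim s^d\sqrt\ell\,.
\]
Since $n\leq Cs^d$, the Cauchy--Schwarz inequality gives
\[
\E\Big[\un_\calG\sum_ie^{-b_i^2/4}\Big]\lesssim s^d\ell^{1/4}=s^d\sigma^4\,.
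\]
We also have $\tau^{-2}s^{2d\gamma}=s^d\tau^{2d-2}\leq s^d\sigma^4$. By \eqref{e.good}, \eqref{e.conditional} and Jensen's inequality,
\[
\E[Y^2]\lesssim w^2+\mu^2s^d\sigma^4\,.
\]
Finally, $\mu^2\lesssim w^2/v^2\lesssim w^2\sigma^{-2}/(1-t)$. This proves \eqref{e.goal}, and with it Proposition~\ref{p.threshold}.\qed

\section{Box-crossing for nodal lines: the proof of Theorem~\ref{t.RSW}}\label{s.RSW}

We use the following facts from \cite[Appendix A]{RV}, valid for non-degenerate fields that satisfy Conditions~\ref{c.basic} and~\ref{c.perco}. The set $\calN_0$ is a.s. a smooth curve, transverse to any given smooth path. A square is crossed by $\calD_0$ with probability $1/2$. Finite unions and intersections of crossing events of $\calD_0$ satisfy the FKG inequality.

We first transfer the theorem of \cite{KT} to the continuum.

\begin{lemma}\label{l.RSW}
For each integer $m\geq1$ there is an absolute constant $c_m>0$ such that, for every such field, every $ms\times s$ rectangle is crossed lengthwise by $\{f>0\}$ with probability at least $c_m$.
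\end{lemma}

\begin{proof}
Declare an edge of $\frac s{2n}\Z^2$ open when $f>0$ at both ends. This percolation is invariant under the symmetries of the lattice, and positively associated by \cite{Pit}. By transversality, the threshold of a given rectangle is a.s. non-zero. By uniform continuity, the lattice crossing events therefore converge a.s. to the continuous ones as $n\to+\infty$. Theorem~\ref{t.KT} gives the result with $c_m=\psi_m(1/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.RSW}]
Let $\delta=\delta(2)$ be as in Theorem~\ref{t.qi}. Choose two disjoint smooth arcs that traverse $\calQ$ between its distinguished sides and extend slightly beyond them. Cover each arc by a finite chain of small rectangles, so that lengthwise crossings of all the rectangles of a chain force a crossing of $\calQ$, and so that the two chains are at positive distance.

Let $A_s$ be the event that all rectangles of the first chain, dilated by $s$, are crossed by $\{f>0\}$. Let $B_s$ be the same event for the second chain and $\{f<0\}$. By Lemma~\ref{l.RSW} and the FKG inequality, both have probability at least some $c>0$. Theorem~\ref{t.qi} gives
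\[
\Pro[A_s\cap B_s]\geq c^2-Cs^{2-\delta-\alpha}\,,
\]
which is at least $c^2/2$ for large $s$. On $A_s\cap B_s$, a.s. a nodal line crosses $s\calQ$ between the positive crossing and the negative one.
\end{proof}

\section{Slow decay: the proof of Proposition~\ref{p.counter}}\label{s.counter}

Let $W$ be a planar white noise. The next lemma follows the sharp threshold argument of \cite{MV,DM}. What we need is that its exponent does not depend on the field.

\begin{lemma}\label{l.sharp}
There is an absolute constant $\alpha_0\in\,]0,1[$ with the following property. Let $q\geq0$ be smooth, radial, compactly supported and non-zero. There is $c=c(q)>0$ such that, for all $R\geq1$ and $u\geq0$, the set $\{q\star W\geq u\}$ joins the boundaries of $[-2R,2R]^2\setminus\,]-R,R[^2$ with probability at most $\exp(-cuR^{\alpha_0})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.RSW} and the FKG inequality, such an annulus contains a negative circuit with probability at least an absolute constant $c_*>0$. For $R=3^j$ with $j$ large, these events are independent. Hence there is an absolute $\alpha_0\in\,]0,1[$ such that $\{q\star W\geq0\}$ joins a given unit square to distance $L$ with probability at most $C(q)L^{-\alpha_0}$.

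Let $P(u)$ be the probability in the statement. To decide the event, pick $R'$ uniformly in $[R,2R]$ and explore, inside the annulus, the components of $\{q\star W\geq u\}$ that meet $\partial[-R',R']^2$. This reveals $W$ only within a bounded distance of these components or of $\partial[-R',R']^2$. Averaging over $R'$, each unit square is revealed with probability at most $C(q)R^{-\alpha_0}$. Since $1-P(u)\geq c_*$, Theorem~\ref{t.OSSS} gives $-P'(u)\geq cR^{\alpha_0}P(u)$ for almost every $u\geq0$. As $P$ is monotone, the lemma follows by integration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.counter}]
Fix $q$ as in the lemma, with $\|q\|_{L^2}=1$. Let $L_1=1$ and let $L_{j+1}\geq(2L_j)^2$ be chosen below. Put
\[
a_j=L_j^{-\alpha_0/2}\,,\qquad q_j=L_j^{-1}q(\cdot/L_j)\,,\qquad g_j=q_j\star W\,,\qquad f=\sum_{j\geq1}a_jg_j\,.
\]
After normalization, $f$ is isotropic and satisfies Conditions~\ref{c.basic} and~\ref{c.perco}. For $i\leq j$, the function $q_i\star q_j$ is at most $CL_i/L_j$ and is supported in $B(0,CL_j)$. Since $\sum_{i\leq j}a_iL_i\leq Ca_jL_j$,
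\[
\kappa(x)\leq C\sum_{j:\,CL_j\geq|x|}a_j^2\leq C|x|^{-\alpha_0}\,.
\]

Write $f_{<j}=\sum_{i<j}a_ig_i$. Apply Lemma~\ref{l.sharp} to $\pm f_{<j}$ with $R=L_j^{2/3}$ and $u=a_j/j$. The probability that $\{|f_{<j}|\geq a_j/j\}\cap B(0,L_j)$ contains a path of diameter at least $10L_j^{2/3}$ is at most
\[
CL_j^2\exp\big(-c_jL_j^{\alpha_0/6}/j\big)\,,
\]
where $c_j>0$ depends only on $L_1,\dots,L_{j-1}$. Choose $L_j$ so large that this is at most $1/j$.

Let $s_j=L_j^{3/4}$. The field $g_j$ has the law of $g_1(\cdot/L_j)$, and both $js_j/L_j$ and $\sum_{i>j}a_i/a_j$ tend to $0$. So $a_j^{-1}(f-f_{<j})-g_j(0)$ tends to $0$ in probability, uniformly on $B(0,js_j)$. Since $g_j(0)$ is a standard Gaussian variable, with probability tending to $1$ we have
\[
\calN_0\cap B(0,js_j)\subseteq\{|f_{<j}|\geq a_j/j\}\,.
\]
For large $j$, a crossing of $s_j\calQ$ lies in this ball and has diameter greater than $10L_j^{2/3}$. The probability that $\calN_0$ contains one therefore tends to $0$.
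\end{proof}

\appendix

\section{Classical tools}\label{s.tools}

\paragraph{Gaussian facts.}
Let $X$ be a non-degenerate centered Gaussian vector with covariance $K$, and let $X_t=tX+\sqrt{1-t^2}X'$ for an independent copy $X'$. For Lipschitz functions $U$ and $V$,
\begin{equation}\label{e.covformula}
\cov(U(X),V(X))=\int_0^1\sum_{i,j}K_{ij}\,\E[\partial_iU(X)\,\partial_jV(X_t)]\,dt\,;
\end{equation}
see for instance \cite[Section 2]{Mui23}.

A centered stationary Gaussian field $F$ on $\R^m$ with $C^8$ covariance is a.s. $C^3$. By Dudley's bound and the Borell--TIS inequality \cite{AT}, for $s\geq1$ and $y\geq0$,
\begin{equation}\label{e.sup}
\Pro\big[\|F\|_{C^3(B(0,2s))}>y\big]\leq Cs^me^{-cy^2}\,.
\end{equation}
The constants depend only on $m$ and on a bound for the derivatives of order at most $8$ of the covariance at $0$.

Finally, let $h_1,\dots,h_n$ belong to the Cameron--Martin space of $F$, with $\|\sum_ic_ih_i\|_\calH^2\leq\sum_ic_i^2$ for all real $c_i$. On an extension of the probability space there is a standard Gaussian vector $\xi$ such that
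\begin{equation}\label{e.split}
F-\sum_i\xi_ih_i\ \text{ is independent of }\xi\,.
\end{equation}
Indeed, the linear functionals of $F$ associated with the $h_i$ have covariance matrix at most the identity. Add to them an independent Gaussian vector with the missing covariance. The result $\xi$ satisfies $\E[F(x)\xi_i]=h_i(x)$, which gives \eqref{e.split}.

\paragraph{A deformation lemma.}
The following is a one-sided form of the usual flow argument of Morse theory. We use Definition~\ref{d.critical}.

\begin{lemma}\label{l.deform}
Let $\varphi$ and $h$ be $C^1$ functions on $\R^d$. Assume that, for every $t\in[0,1]$, we have $h\geq0$ in a neighborhood of each $0$-critical point of $\varphi+th$. If $T(\varphi)>0$, then $T(\varphi+h)>0$.
\end{lemma}

\begin{proof}
Write $\varphi^t=\varphi+th$. Let $(x,t)\in\calE\times[0,1]$ satisfy $\varphi^t(x)=0$. There is a vector $V$, parallel to all the walls through $x$, such that $h+V\cdot\nabla\varphi^t\geq0$ near $(x,t)$. Indeed, take $V=0$ if $x$ is $0$-critical, and a large multiple of $\nabla^*\varphi^t(x)$ otherwise. Shrink the neighborhood so that it meets no other wall.

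By compactness and a partition of unity, there is a smooth compactly supported vector field $V(x,t)$, tangent to every wall, such that $h+V\cdot\nabla\varphi^t\geq0$ at all points of $\calE\times[0,1]$ where $|\varphi^t|$ is small enough. Its flow preserves each wall and both of its sides, hence $\calE$ and the targets. Along a trajectory $(x_t)$ in $\calE$, the derivative of $\varphi^t(x_t)$ is non-negative whenever this value is close to $0$. So a positive value stays positive, and the flow maps a crossing of $\{\varphi>0\}$ to a crossing of $\{\varphi+h>0\}$.
\end{proof}

\paragraph{Two results from percolation theory.}
Neither is used in the proof of Theorem~\ref{t.qi}.

\begin{thm}[{\cite[Theorem 1]{KT}}]\label{t.KT}
For each $m\geq1$ there is an increasing homeomorphism $\psi_m$ of $[0,1]$ with the following property. Consider a positively associated bond percolation on $\Z^2$ that is invariant under the symmetries of the lattice. Let $\mathcal C(a,b)$ be the event that $[-a,a]\times[-b,b]$ is crossed from left to right. Then $\Pro[\mathcal C(mn,n)]\geq\psi_m(\Pro[\mathcal C(n,mn)])$ for all $n\geq1$.
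\end{thm}

The second combines the inequality of \cite{OSSS} with the $L^2$ Russo-type inequality of \cite[Section 1]{DM}.

\begin{thm}\label{t.OSSS}
Let $q\neq0$ be smooth, radial and compactly supported. Let $P(u)$ be the probability that $\{q\star W\geq u\}$ joins the boundaries of a given annulus. Suppose that a randomized algorithm decides this event by revealing $W$ on unit squares, and that each square is revealed with probability at most $\vartheta$. If $P$ is differentiable at $u$, then $-P'(u)\geq c(q)\,P(u)(1-P(u))/\vartheta$, where $c(q)>0$.
\end{thm}

\end{document}
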